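\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\emb}{\operatorname{emb}}
\newcommand{\imm}{\operatorname{imm}}
\newcommand{\zcl}{\operatorname{zcl}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Embedding dimension of closed manifolds]{Embedding dimension of closed manifolds and of oriented Grassmann manifolds}
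\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The embedding conjecture predicts that every closed smooth $n$-manifold embeds in $\R^{2n-\alpha(n)+1}$, where $\alpha(n)$ is the number of ones in the binary expansion of $n$. We prove that, for all $n$ outside a set of density zero, every closed smooth $n$-manifold embeds in Euclidean space of dimension $2n-\frac23\alpha(n)+O(\log\log n)$. So for almost all $n$ the best possible improvement of Whitney's bound $2n$ is of order $\log n$. For fixed $k$ we also determine, up to $O(\log n)$, the embedding and immersion dimensions of the Grassmann manifold $\widetilde G_{n,k}$ of oriented $k$-planes in $\R^n$. For $k=3$ both are $5n+O(\log n)$.
\end{abstract}

\maketitle

\section{Introduction}

The embedding dimension of a closed smooth manifold $M$, denoted by $\emb(M)$, is the least integer $N$ such that $M$ embeds smoothly in $\R^N$. The immersion dimension $\imm(M)$ is defined in the same way. By a theorem of Haefliger \cite{Haefliger}, in the metastable range $\emb(M)$ is the Schwarz genus of a double covering, the one that forgets the order of two distinct points of $M$. It is thus an invariant of the same kind as topological complexity, and for projective spaces the latter is equivalent to the immersion dimension \cite{FTY}. Lower bounds for these invariants come from cohomology, and they depend on binary expansions. For the topological complexity of the oriented Grassmannians $\widetilde G_{n,3}$, such bounds were worked out by Colovi\'c, Prvulovi\'c and Radovanovi\'c \cite{CPR}. Upper bounds are harder to get, since they require control of all higher obstructions.

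Let $e(n)$ be the maximum of $\emb(M)$ over all closed smooth $n$-manifolds, and let $\alpha(n)$ be the number of ones in the binary expansion of $n$. Whitney \cite{Whitney} proved in 1944 that $e(n)\le2n$, and products of real projective spaces show that $e(n)\ge2n-\alpha(n)+1$. The \emph{embedding conjecture} states that this lower bound is the exact value (see \cite{Gitler} for the early history of the subject). Massey \cite{Massey} showed that Stiefel--Whitney classes give no obstruction to it, and R.~Brown \cite{Brown} proved it up to cobordism. Haefliger and Hirsch \cite{HH} obtained $e(n)\le2n-1$ when $n>4$ is not a power of two. The corresponding conjecture for immersions was proved by R.~Cohen \cite{Cohen}, who completed a program of E.~Brown and Peterson \cite{BP}. For embeddings, as far as we know, it has remained open even whether $2n-e(n)$ is unbounded.

In this paper we prove that if all integers $m$ with $n-3s<m\le n+s+1$ satisfy $\alpha(m)\ge3s$, then every closed smooth $n$-manifold embeds in $\R^{2n-2s+2}$ (Theorem \ref{main}). Consequently,
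\[2n-\alpha(n)+1\le e(n)\le2n-\tfrac23\alpha(n)+O(\log\log n)\]
for all $n$ outside a set of density zero. For almost all $n$ the difference $2n-e(n)$ therefore lies between $(\frac13-o(1))\log_2n$ and $(\frac12+o(1))\log_2n$. We do not obtain the full conjecture. Our coefficient is $\frac23$ instead of $1$, and the theorem gives nothing in certain dimensions, such as $n=2^t-1$.

We then consider the manifolds $\widetilde G_{n,k}$, of dimension $k(n-k)$. Nonimmersion theorems for Grassmannians have been obtained from Stiefel--Whitney classes \cite{HS} and from integrality theorems \cite{Walgenbach}. We prove that for fixed $k$ both $\emb(\widetilde G_{n,k})$ and $\imm(\widetilde G_{n,k})$ are equal to
\[\big(k+2\lfloor k/2\rfloor\big)(n-k)+O(\log n)\]
(Theorem \ref{grass}). For odd $k$ this is smaller than Whitney's bound by about $n$. Our bounds are collected in Table \ref{table}.

The main tool is naturality. Haefliger's obstruction is the value, on the fundamental class, of an operation defined for every space equipped with a parametrized spectrum. Massey's theorem rests on the fact that there is no nonzero natural homomorphism $H_m\to H_j$ in mod $2$ homology when $\alpha(m)>j$. We show that the whole spectrum of natural transformations vanishes, using a lemma of Pirashvili from functor homology. After the normal bundle is resolved by constant parametrized spectra, this forces the obstruction to have high Adams filtration, and the vanishing line of Adams does the rest. Cohen's theorem is not used.

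Section \ref{prel} describes the obstruction and collects what we need about Adams filtration and functor homology. Section \ref{sec main} contains the proof of the embedding theorem. Section \ref{sec grass} deals with oriented Grassmannians, and ends with a short proof, independent of the rest, of the conjecture on zero-divisor cup-length stated in \cite{CPR}.

Homology and cohomology have coefficients in $\Z_2=\Z/2$, vector spaces are over $\Z_2$, and $H$ denotes the Eilenberg--Mac\,Lane spectrum of $\Z_2$.

\section{Preliminaries}
\label{prel}

We work with $\infty$-categories, so that all diagrams, limits and colimits are homotopy coherent. Let $\mathcal S$ be the $\infty$-category of unbased finite CW complexes and $\Sp$ that of spectra. We write $\Map$ for mapping spaces and $\map$ for mapping spectra. A vector space is identified with its Eilenberg--Mac\,Lane spectrum. A spectrum is \emph{$j$-connective} if its homotopy groups vanish below degree $j$, and \emph{$j$-truncated} if they vanish above degree $j$. The corresponding truncation functors are $\tau_{\ge j}$ and $\tau_{\le j}$. For diagrams of spectra these notions are understood objectwise. A \emph{$C_2$-spectrum} is a functor $BC_2\to\Sp$. The sign representation of $C_2$ is $\sigma$, and $a:S^0\to S^\sigma$ is the inclusion.

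\subsection{Background on the embedding obstruction}

Let $\mathcal P$ be the $\infty$-category of pairs $(B,L)$, where $B\in\mathcal S$ and $L:B\to\Sp$ is a parametrized spectrum with $0$-connective fibers. A morphism $(B,L)\to(B',L')$ consists of a map $f:B\to B'$ and a map $L\to f^*L'$. We denote the colimit of $L$ by $Z(B,L)$. If $L$ is a spherical fibration this is its Thom spectrum, and if $L$ is constant with value $E$ it is $B_+\wedge E$.

The diagonal of $B$ induces a natural map of $C_2$-spectra
\[Z(B,L\wedge L)\longrightarrow Z(B,L)\wedge Z(B,L),\]
where $C_2$ interchanges the factors. Let $Q(B,L)$ be its cofiber. For $c\ge0$ we smash with $S^{c\sigma}$ and take homotopy orbits. This gives a cofiber sequence
\begin{equation}\label{cofiber}
Y'_c\longrightarrow Y''_c\longrightarrow Y_c
\end{equation}
of functors on $\mathcal P$ with $c$-connective values, in which
\begin{align*}
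Y'_c(B,L)&=\big(S^{c\sigma}\wedge Z(B,L\wedge L)\big)_{hC_2},\\
Y''_c(B,L)&=\big(S^{c\sigma}\wedge Z(B,L)\wedge Z(B,L)\big)_{hC_2},\\
Y_c(B,L)&=\big(S^{c\sigma}\wedge Q(B,L)\big)_{hC_2}.
\end{align*}

If $B$ is a finite simplicial complex, then $B\times B$ is obtained from its diagonal by attaching finitely many free $C_2$-cells. Hence $S^{c\sigma}\wedge Q(B,L)$ has a finite filtration whose quotients are induced from the trivial group, and the norm map from its homotopy orbits to its homotopy fixed points is an equivalence. Using the diagonal of the based space $\Omega^\infty Z$, we obtain a natural transformation
\begin{equation}\label{theta}
\theta_c:\Sigma^\infty\Omega^\infty Z\longrightarrow(Z\wedge Z)^{hC_2}\longrightarrow Q^{hC_2}\stackrel{a^c}\longrightarrow(S^{c\sigma}\wedge Q)^{hC_2}\simeq Y_c.
\end{equation}
An element $x\in\pi_nZ(B,L)$ is represented by a based map $S^n\to\Omega^\infty Z(B,L)$, and so it determines an element $\theta_c(x)\in\pi_nY_c(B,L)$. Clearly $\theta_c(0)=0$ and $\theta_{c+1}=a\theta_c$.

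Let $M$ be a closed smooth $n$-manifold with tangent bundle $T$. Let $\nu$ be the spherical fibration of the virtual bundle $\R^n-T$, and let $[M]\in\pi_nZ(M,\nu)$ be the Pontryagin--Thom class. The following is a known way of stating Haefliger's theorem (compare the bordism formulation in \cite{Dax}).

\begin{proposition}\label{haefliger}
If $2c\ge n+3$ and $\theta_c[M]=0$, then $M$ embeds in $\R^{n+c}$.
\end{proposition}
\begin{proof}
Let $N=n+c$, and let $F$ be the complement of an invariant open tubular neighborhood of the diagonal in $M\times M$. There is an equivariant cofiber sequence $F_+\to(M\times M)_+\to M^{T\otimes\sigma}$. By Atiyah duality its Spanier--Whitehead dual is
\[M^{-T-T\otimes\sigma}\longrightarrow M^{-T}\wedge M^{-T}\longrightarrow DF_+,\]
where the first map is induced by the diagonal. Therefore $DF_+\simeq S^{-n-n\sigma}\wedge Q(M,\nu)$, and the dual of $F_+\to S^0$ is the image of $[M]\wedge[M]$. The diagonal $S^n\to S^n\wedge S^n=S^{n+n\sigma}$ is $a^n$. So $\theta_c[M]$ is adjoint to the equivariant stable map
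\[F_+\longrightarrow S^0\stackrel{a^N}\longrightarrow S^{N\sigma}.\]
This is the stable cohomotopy Euler class of the bundle $N\sigma$ over $F/C_2$. Since $\dim F=2n<2(N-1)$, its vanishing implies that the bundle has a nowhere zero section \cite[Part II, Section 4]{CJ}. Thus there is an equivariant map from the complement of the diagonal in $M\times M$ to $S^{N-1}$. As $2N\ge3(n+1)$, the theorem of Haefliger \cite{Haefliger} says that $M$ then embeds in $\R^N$.
\end{proof}

\subsection{Background on Adams filtration}

Let $\overline H$ be the fiber of the unit $S^0\to H$. An element of $\pi_*X$ has \emph{Adams filtration at least $r$} if it lifts to $\overline H^{\wedge r}\wedge X$. This holds whenever it factors through a composite of $r$ maps that are zero in homology.

\begin{lemma}\label{detect}
Let $X\to X^\bullet$ be a coaugmented cosimplicial spectrum for which the complex $0\to H_*X\to H_*X^0\to H_*X^1\to\cdots$ is exact. Then every element of the kernel of $\pi_*X\to\pi_*\Tot_{r-1}X^\bullet$ has Adams filtration at least $r$.
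\end{lemma}
\begin{proof}
Let $F_0=X$, and let $F_q$ be the fiber of $X\to\Tot_{q-1}X^\bullet$. There are cofiber sequences $F_{q+1}\to F_q\to\Sigma^{-q}N^q$, where $H_*N^\bullet$ is the normalized complex of $H_*X^\bullet$. By exactness and induction on $q$, the group $H_*F_q$ maps isomorphically onto the cocycles in $H_*\Sigma^{-q}N^q$. Hence all maps $F_{q+1}\to F_q$ are zero in homology. An element of the kernel lifts to $F_r$.
\end{proof}

\begin{lemma}\label{vanish}
Let $(B,L)\in\mathcal P$ and $1\le d\le2r-3$. If $y\in\pi_{c+d}Y_c(B,L)$ has Adams filtration at least $r$, then $ay=0$ in $\pi_{c+d}Y_{c+1}(B,L)$.
\end{lemma}
\begin{proof}
The spectrum $P=(S^{-\sigma})_{hC_2}=\R P_{-1}^\infty$ is $(-1)$-connective, its homotopy groups are finite $2$-groups, and its cohomology is free over the exterior algebra on $Sq^1$. The vanishing theorem of Adams \cite[Theorem 2.1]{Adams} shows that its Adams $E_2$-term is zero in bidegrees $(s,t)$ with $t-s<2s-3$. So the $r$-th stage of a minimal Adams resolution of $P$ is $(2r-3)$-connective, and in particular $d$-connective. The map $\overline H^{\wedge r}\wedge P\to P$ factors through this stage. By the adjunction between homotopy orbits and trivial actions, it follows that the map of $C_2$-spectra
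\[\overline H^{\wedge r}\wedge S^{-\sigma}\longrightarrow S^{-\sigma}\stackrel{a}\longrightarrow S^0\longrightarrow\tau_{\le d-1}S^0\]
is null. We smash it with $S^{(c+1)\sigma}\wedge Q(B,L)$ and take homotopy orbits. We find that $ay$ maps to zero in $\pi_{c+d}\big(\tau_{\le d-1}S^0\wedge Y_{c+1}(B,L)\big)$. This group is $\pi_{c+d}Y_{c+1}(B,L)$, because $Y_{c+1}(B,L)$ is $(c+1)$-connective.
\end{proof}

\subsection{Background on functor homology}

Let $\mathcal F$ be the abelian category of all functors from finite dimensional vector spaces to vector spaces, and let $I\in\mathcal F$ be the inclusion. The functors $P_W=\Z_2[\Hom(W,-)]$ are projective generators of $\mathcal F$, and $\Hom_{\mathcal F}(P_W,F)=F(W)$. Pirashvili's lemma (see \cite[Lemme 0.4]{FLS}) states that
\begin{equation}\label{pirashvili}
F(0)=F'(0)=0\quad\Longrightarrow\quad\Ext^*_{\mathcal F}(I,F\otimes F')=0.
\end{equation}
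For $m,j\ge0$ we define $G_{m,j}\in\mathcal F$ by $G_{m,j}(W)=H^m\big(K(W^*,j)\big)$.

\begin{lemma}\label{EM}
If $\alpha(m)>j$, then $\Ext^*_{\mathcal F}(I,G_{m,j})=0$.
\end{lemma}
\begin{proof}
For $j=0$ the functor is zero, so let $j\ge1$. By Serre's theorem \cite{Serre}, $H^*(K(W^*,j))$ is the symmetric algebra on the images of $W=H^j(K(W^*,j))$ under the admissible Steenrod operations of excess less than $j$. These copies of $W$ lie in degrees of the form $1+2^{h_1}+\dots+2^{h_{j-1}}$, and the description is natural in $W$. Hence $G_{m,j}$ is a finite direct sum of functors
\[\Sym^{b_1}\otimes\cdots\otimes\Sym^{b_p},\qquad b_1e_1+\dots+b_pe_p=m,\]
where $b_i\ge1$ and $\alpha(e_i)\le j$. If $p\ge2$, then (\ref{pirashvili}) applies. If $p=1$, then $b=b_1$ is not a power of two, since $\alpha(m)>j$. So $\binom bi$ is odd for some $i$ with $0<i<b$. Comultiplication and multiplication then make $\Sym^b$ a retract of $\Sym^i\otimes\Sym^{b-i}$, and (\ref{pirashvili}) applies again.
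\end{proof}

\section{The embedding dimension of a closed manifold}
\label{sec main}

The main result of the paper is the following.

\begin{theorem}\label{main}
Let $s\ge1$ and $n\ge3s$ be integers such that $\alpha(m)\ge3s$ whenever $n-3s<m\le n+s+1$. Then every closed smooth $n$-manifold embeds smoothly in $\R^{2n-2s+2}$.
\end{theorem}

\begin{corollary}\label{density}
For all $n$ outside a set of density zero,
\[e(n)\le2n-\tfrac23\alpha(n)+O(\log\log n).\]
\end{corollary}
\begin{proof}
Let $2^{t-1}\le n<2^t$ and $\kappa=\lceil2\log_2t\rceil$. All but a fraction $O(1/t)$ of these $n$ are at distance more than $t+1$ from every multiple of $2^\kappa$. For such $n$, an integer $m$ with $|m-n|\le t+1$ differs from $n$ only in the last $\kappa$ binary digits, so $\alpha(m)\ge\alpha(n)-\kappa$. We apply Theorem \ref{main} with $s=\lfloor(\alpha(n)-\kappa)/3\rfloor$, or Whitney's theorem if $s<1$.
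\end{proof}

Since $\alpha(n)=(\frac12+o(1))\log_2n$ on a set of density one, the estimates for $2n-e(n)$ in the introduction follow. We will deduce Theorem \ref{main} from the next proposition.

\begin{proposition}\label{filtration}
Let $d,r\ge1$ and $n\ge d+r$, and suppose that $\alpha(m)\ge d+r$ whenever $n-d-r<m\le n+r$. Then for every closed smooth $n$-manifold $M$ the class $\theta_{n-d}[M]$ has Adams filtration at least $r$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Put $d=2s-1$ and $r=s+1$, so that $d+r=3s$ and $d=2r-3$. Proposition \ref{filtration} and Lemma \ref{vanish} give $\theta_c[M]=0$ for $c=n-d+1=n-2s+2$. From $\alpha(n)\ge3s$ we get $n\ge2^{3s}-1\ge4s-1$, that is, $2c\ge n+3$. So Proposition \ref{haefliger} applies.
\end{proof}

We prove Proposition \ref{filtration} in four steps.

\subsection{Natural transformations of homology functors}

For a finite, possibly empty, sequence $J=(j_1,\ldots,j_q)$ of nonnegative integers, let $|J|=j_1+\dots+j_q$, and let $H_J$ be the functor on $\mathcal S$ given by
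\[H_J(B)=H_{j_1}(B)\otimes\cdots\otimes H_{j_q}(B).\]

\begin{lemma}\label{orthogonal}
If $\alpha(m)>|J|$, then $\map(H_m,H_J)=0$ in the $\infty$-category of functors $\mathcal S\to\Sp$.
\end{lemma}
\begin{proof}
The spectrum in question is that of $H$-linear natural maps $H\wedge H_m\to H_J$. The source is $0$-connective, each of its homotopy functors is a finite sum of copies of $H_m$, and the target is $0$-truncated. By the Postnikov filtration of the source, it suffices to prove the lemma for functors with values in $H$-modules. All values of $H_m$ and $H_J$ are finite dimensional, so we may pass to linear duals. We must then show that
\[\map(H^{j_1}\otimes\cdots\otimes H^{j_q},H^m)=0\]
among contravariant functors from $\mathcal S$ to $H$-modules, where tensor products are over $H$.

Let $C^j(B)=\tau_{\ge0}\map(B_+,\Sigma^jH)$. There are cofiber sequences $\Sigma C^{j-1}\to C^j\to H^j$, and $C^{-1}=0$. It is therefore enough to prove
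\begin{equation}\label{CJ}
\map(C^{j_1}\otimes\cdots\otimes C^{j_q},H^m)=0
\end{equation}
for all $J$ with $|J|<\alpha(m)$.

For a CW complex $K$ of finite type, put $h_K(B)=H\wedge\Map(B,K)_+$. This functor is the colimit of the corresponding functors for the skeleta of $K$. By the Yoneda lemma,
\begin{equation}\label{yoneda}
\map(h_K,H^m)=H^m(K),
\end{equation}
concentrated in degree zero. When $K$ is a point, this is the case $q=0$ of (\ref{CJ}). Note also that $h_K\otimes h_{K'}=h_{K\times K'}$.

A functor $F\in\mathcal F$ extends to all vector spaces by filtered colimits, and then to $0$-connective $H$-modules by applying it degreewise to simplicial vector spaces. For this extension $I(C)=C$ and $P_W(C)=H\wedge\Omega^\infty(W^*\otimes C)_+$. In particular,
\[P_W(C^j)=h_{K(W^*,j)},\]
naturally in $W$. Choose a simplicial resolution $P_\bullet\to I$ whose terms are sums of functors $P_W$. Then $C^{j_1}\otimes\cdots\otimes C^{j_q}$ is the realization of the $q$-fold simplicial object $P_\bullet(C^{j_1})\otimes\cdots\otimes P_\bullet(C^{j_q})$. By (\ref{yoneda}) and the K\"unneth formula, the homotopy groups of the spectrum in (\ref{CJ}) are the total cohomology groups of the $q$-fold cochain complex
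\[\bigoplus_{m_1+\dots+m_q=m}\Hom\big(P_\bullet\boxtimes\cdots\boxtimes P_\bullet,\ G_{m_1,j_1}\boxtimes\cdots\boxtimes G_{m_q,j_q}\big).\]
Here $\boxtimes$ is the external tensor product, and $\Hom$ is taken among functors of $q$ vector spaces. For each summand we have $\alpha(m_1)+\dots+\alpha(m_q)\ge\alpha(m)>|J|$, so $\alpha(m_i)>j_i$ for some $i$. By Lemma \ref{EM} that summand is exact in the $i$-th direction. Hence the total cohomology is zero.
\end{proof}

\subsection{Functors of bounded weight}

From now on we fix a closed smooth $n$-manifold $M$. Let $\mathcal C$ be the $\infty$-category of spaces under $M$, whose objects are the maps $M\to B$ with $B\in\mathcal S$. We denote such an object simply by $B$, and we regard $H_J$ as a functor on $\mathcal C$. Each $A\in\mathcal C$ gives a functor $A\sqcup-:\mathcal S\to\mathcal C$.

We say that $\Psi:\mathcal C\to\Sp$ has \emph{weight at most $w$} if
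\[\map\big(H_m,\Psi(A\sqcup-)\big)=0\qquad\mbox{for all }A\in\mathcal C\mbox{ and all }m\mbox{ with }\alpha(m)>w.\]
These functors are closed under suspensions, desuspensions and extensions. Since $H_J(A\sqcup-)$ is a finite sum of functors $H_{J'}$, with $J'$ a subsequence of $J$, Lemma \ref{orthogonal} shows that $H_J$ has weight at most $|J|$.

\begin{lemma}\label{ideal}
Let $\Psi$ have weight at most $w$, and let $\alpha(m)>w$. Then for every functor $\Phi$ from $\mathcal C$ to vector spaces, $\map(H_m\otimes\Phi,\Psi)=0$ in the $\infty$-category of functors $\mathcal C\to\Sp$.
\end{lemma}
\begin{proof}
We allow $\Phi$ to take values in $H$-modules. Such functors are generated under colimits and desuspensions by the functors $H\wedge\Map_{\mathcal C}(A,-)_+$ with $A\in\mathcal C$, so we may assume that $\Phi$ is one of these. For $X\in\mathcal S$ and $B\in\mathcal C$ we have
\[\Map_{\mathcal C}(A\sqcup X,B)=\Map_{\mathcal C}(A,B)\times\Map(X,B).\]
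It follows that $H_m\otimes\Phi=\Map_{\mathcal C}(A,-)_+\wedge H_m$ is the left Kan extension of $H_m$ along $A\sqcup-$. Therefore $\map(H_m\otimes\Phi,\Psi)=\map(H_m,\Psi(A\sqcup-))=0$.
\end{proof}

Call a functor $X:\mathcal C\to\Sp$ \emph{standard} if it has the form $X(B)=E\wedge B_+^{\wedge q}$, where $q\ge0$ and $E$ is a fixed $0$-connective spectrum whose homology is of finite type. By the K\"unneth formula, $H_uX$ is then a finite sum of functors $H_J$ with $|J|\le u$.

\begin{lemma}\label{square}
If $X$ and $X'$ are standard, then the functor
\[H_{c+i}\big(X'\wedge(S^{c\sigma}\wedge X\wedge X)_{hC_2}\big)\]
has weight at most $i$.
\end{lemma}
\begin{proof}
The factor $S^{c\sigma}$ only shifts homology by $c$, and the homotopy orbit spectral sequence of a smash square collapses. So our functor has a natural finite filtration whose quotients are finite sums of functors of the following three kinds:
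\begin{itemize}
\item $H_vX'\otimes H_uX\otimes H_{u'}X$, with $v+u+u'=i$;
\item $H_vX'\otimes H_uX$, with $v+2u<i$;
\item $H_vX'\otimes\Sym^2H_uX$, with $v+2u=i$.
\end{itemize}
The first two kinds are finite sums of functors $H_J$ with $|J|\le i$. For the third, put $U=H_uX$ and $V=H_vX'$. Let $\alpha(m)>i$ and $A\in\mathcal C$, and write $R(\Psi)=\map(H_m,\Psi(A\sqcup-))$. We know that $R(V\otimes U)=0$ and $R(V\otimes U\otimes U)=0$. The natural exact sequences
\[0\to U\to\Sym^2U\to\Lambda^2U\to0,\qquad0\to\Lambda^2U\to U\otimes U\to\Sym^2U\to0\]
now give
\[R(V\otimes\Sym^2U)\simeq R(V\otimes\Lambda^2U)\simeq\Sigma^{-1}R(V\otimes\Sym^2U).\]
This spectrum is $0$-truncated, being a mapping spectrum between functors concentrated in degree zero. As it is equivalent to its desuspension, it is zero.
\end{proof}

\subsection{A resolution of the normal fibration}

The lemmas above concern homology with constant coefficients. In order to use them we resolve $\nu$ by constant parametrized spectra.

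The functor $(B,L)\mapsto\big(B,H\wedge Z(B,L)\big)$ goes from $\mathcal P$ to the product of $\mathcal S$ and the $\infty$-category of $0$-connective $H$-modules. It has a right adjoint, which sends $(B,E)$ to $B$ with the constant parametrized spectrum $E$. Let $\mathbb T$ be the resulting monad on $\mathcal P$.

For an object $f:M\to B$ of $\mathcal C$, let $f_!\nu$ be the left Kan extension of $\nu$ along $f$. The pair $(B,f_!\nu)$ depends functorially on $B\in\mathcal C$, and $Z(B,f_!\nu)=Z(M,\nu)$ does not depend on $B$. We define a coaugmented cosimplicial functor $\mathcal C\to\mathcal P$ by
\[(B,f_!\nu)\longrightarrow(B,L^\bullet)=\mathbb T^{\bullet+1}(B,f_!\nu).\]
For each $q$ the parametrized spectrum $L^q$ is constant, naturally in $B$, and its value is the $H$-module
\begin{equation}\label{Eq}
E^q(B)=H^{\wedge(q+1)}\wedge B_+^{\wedge q}\wedge Z(M,\nu).
\end{equation}
Thus $E^q$ is a standard functor. The cofaces of $L^\bullet$ are not all constant over $B$, and they carry the twisting of $\nu$.

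Let $H^{\wedge(\bullet+1)}$ be the usual cosimplicial Adams resolution of $S^0$. For fixed $c$ we put
\[Y^q(B)=H^{\wedge(q+1)}\wedge Y_c(B,L^q),\]
with the diagonal cosimplicial structure. The identity map makes $M$ an object of $\mathcal C$, and we have a coaugmentation $Y_c(M,\nu)\to Y^\bullet(M)$.

\begin{lemma}\label{resolution}
The coaugmented cosimplicial spectrum $Y_c(M,\nu)\to Y^\bullet(M)$ satisfies the hypothesis of Lemma \ref{detect}.
\end{lemma}
\begin{proof}
Over $B=M$, the object $H\wedge L^\bullet$ is the monadic resolution of $H\wedge\nu$ for the adjunction between parametrized $H$-modules over $M$ and $(H\wedge H)$-modules. By the Thom isomorphism, $H\wedge\nu$ is constant with value $H$, so it lies in the image of the right adjoint. Hence $H\wedge\nu\to H\wedge L^\bullet$ has extra codegeneracies.

Smashing with $H$ is symmetric monoidal and preserves colimits. So $H\wedge Y_c(M,L)$ is a functor of the parametrized $H$-module $H\wedge L$. Extra codegeneracies are preserved by every functor, and therefore $H_*Y_c(M,L^\bullet)$ is a resolution of $H_*Y_c(M,\nu)$. Also, $H_*(H^{\wedge(\bullet+1)})$ is a resolution of $\Z_2$. The lemma follows from the K\"unneth and Eilenberg--Zilber theorems.
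\end{proof}

\subsection{The Adams filtration of the obstruction}

\begin{proof}[Proof of Proposition \ref{filtration}]
Put $c=n-d$ and $w=d+r-1$. Then $c+w+1=n+r$, and the hypothesis reads
\begin{equation}\label{hyp}
\alpha(m)>w\qquad\mbox{for }n-w\le m\le n+r.
\end{equation}

We first truncate the target of $\theta_c$. With the notation of (\ref{cofiber}), let $\overline Y{}^q(B)$ be the cofiber of
\begin{equation}\label{Ybar}
\tau_{\le c+w}\big(H^{\wedge(q+1)}\wedge Y'_c(B,L^q)\big)\longrightarrow\tau_{\le c+w}\big(H^{\wedge(q+1)}\wedge Y''_c(B,L^q)\big).
\end{equation}
This defines a cosimplicial functor $\overline Y{}^\bullet$ on $\mathcal C$ with the following properties.
\begin{itemize}
\item[(a)] Each $\overline Y{}^q$ is $(n+r)$-truncated, and the fiber of the natural map $Y^q\to\overline Y{}^q$ is $(n+r)$-connective.
\item[(b)] Each $\overline Y{}^q$ has weight at most $w$.
\item[(c)] Replacing $L^\bullet$ by its fiberwise truncation $\tau_{\le w}L^\bullet$ does not change $\overline Y{}^\bullet$.
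\end{itemize}
Property (a) is immediate from the definition. For (b), observe that
\begin{align*}
Y'_c(B,L^q)&=B_+\wedge(S^{c\sigma}\wedge E^q\wedge E^q)_{hC_2},\\
Y''_c(B,L^q)&=\big(S^{c\sigma}\wedge(B_+\wedge E^q)\wedge(B_+\wedge E^q)\big)_{hC_2}.
\end{align*}
The two terms of (\ref{Ybar}) have homotopy only in degrees $c+i$ with $0\le i\le w$. By (\ref{Eq}) and Lemma \ref{square}, applied with $X'=H^{\wedge q}\wedge B_+$ and with $X'=H^{\wedge q}$, all their homotopy functors have weight at most $w$. This proves (b). For (c), the fiber of $L^q\to\tau_{\le w}L^q$ is $(w+1)$-connective, so the induced maps on $Y'_c$ and $Y''_c$ have $(c+w+1)$-connective fibers.

Next we truncate the source. Let
\[Z^\bullet(B)=\tau_{\ge n}Z(B,\tau_{\le w}L^\bullet).\]
By (c), the transformation (\ref{theta}) induces a map of cosimplicial functors on $\mathcal C$,
\begin{equation}\label{thetabar}
\Sigma^\infty\Omega^\infty Z^\bullet\longrightarrow\overline Y{}^\bullet.
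\end{equation}
We claim that this map is null. Since $Z^q$ is $n$-connective, the fiber of the counit $\Sigma^\infty\Omega^\infty Z^q\to Z^q$ is $2n$-connective. By (a) and the inequality $r<n$, the map (\ref{thetabar}) factors through a map of cosimplicial functors $Z^\bullet\to\overline Y{}^\bullet$. The space of such maps is a limit (an end) of the spaces $\Map(Z^q,\overline Y{}^{q'})$ of natural transformations on $\mathcal C$. So it suffices to show that each of these spaces is contractible.

By (a) we may replace $Z^q$ by $\tau_{\le n+r}Z^q$. Since $Z(B,\tau_{\le w}L^q)=B_+\wedge\tau_{\le w}E^q$ and $E^q$ is an $H$-module, the homotopy functors of $\tau_{\le n+r}Z^q$ are
\[\bigoplus_{i=0}^wH_{u-i}\otimes\pi_iE^q,\qquad n\le u\le n+r.\]
Here $\alpha(u-i)>w$ by (\ref{hyp}). It follows from (b) and Lemma \ref{ideal} that $\map(\tau_{\le n+r}Z^q,\overline Y{}^{q'})=0$, and the claim is proved.

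Finally we evaluate at $B=M$. The class $[M]$ gives a map from the constant cosimplicial spectrum $S^n$ to $Z(M,\tau_{\le w}L^\bullet)$, and this map lifts to $Z^\bullet(M)$. By naturality of $\theta_c$, the composite
\[S^n\xrightarrow{\ \theta_c[M]\ }Y_c(M,\nu)\longrightarrow Y^\bullet(M)\longrightarrow\overline Y{}^\bullet(M)\]
factors through (\ref{thetabar}). Hence $\theta_c[M]$ maps to zero in $\pi_n\Tot_{r-1}\overline Y{}^\bullet(M)$. The functor $\Tot_{r-1}$ lowers connectivity by at most $r-1$. So by (a) the map
\[\Tot_{r-1}Y^\bullet(M)\longrightarrow\Tot_{r-1}\overline Y{}^\bullet(M)\]
has $(n+1)$-connective fiber, and it is injective on $\pi_n$. Thus $\theta_c[M]$ maps to zero in $\pi_n\Tot_{r-1}Y^\bullet(M)$. By Lemmas \ref{resolution} and \ref{detect} it has Adams filtration at least $r$.
\end{proof}

\begin{remark}
To gain $d$ dimensions through Lemma \ref{vanish} we need Adams filtration about $d/2$, and for this Proposition \ref{filtration} needs about $d+d/2$ binary ones. This is the origin of the coefficient $\frac23$.
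\end{remark}

\section{The embedding dimension of $\widetilde G_{n,k}$}
\label{sec grass}

In this section $k\ge3$ is fixed, $l=\lfloor k/2\rfloor$, and $n\ge2k$. We write $M=\widetilde G_{n,k}$, so that now $\dim M=k(n-k)$.

\begin{theorem}\label{grass}
There is a constant $C$, depending only on $k$, such that
\[(k+2l)(n-k)-C\log n\le\imm(\widetilde G_{n,k})\le\emb(\widetilde G_{n,k})\le(k+2l)(n-k)+1.\]
\end{theorem}

For even $k$ the upper bound follows from Whitney's theorem. For odd $k$ we combine the naturality of $\theta_c$ with the transfer of Becker and Gottlieb \cite{BG}.

\begin{proposition}\label{upper}
If $k$ is odd, then $\widetilde G_{n,k}$ embeds in $\R^{(2k-1)(n-k)+1}$.
\end{proposition}
\begin{proof}
Let $G=SO(k)$, with Lie algebra $\mathfrak g$ and standard representation $E$. Then $M=V/G$, where $V$ is the Stiefel manifold of orthonormal $k$-frames in $\R^n$. The manifold $V$ is a regular level set of the equivariant map $E^{\oplus n}\to\Sym^2E$ which sends $(v_1,\ldots,v_k)$ to its Gram matrix. So it is equivariantly framed by the virtual representation $W=nE-\Sym^2E$. The tangent bundle of $M$ is stably associated with $W-\mathfrak g$, and hence $\nu$ is pulled back from a spherical fibration $L$ over $BG$.

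We show that $[M]$ maps to zero in the homotopy of the Thom spectrum $Z(BG,L)$. Under the Adams isomorphism \cite[II.7]{LMS} this image corresponds to the equivariant Pontryagin--Thom class
\[x:S^W\longrightarrow\Sigma^\infty V_+\longrightarrow\Sigma^\infty EG_+\]
in the genuine $G$-equivariant stable category. Let $G'=S(O(k-1)\times O(1))$. Let $\overline V$ be the set of all $(v_1,\ldots,v_k)$ such that $v_1,\ldots,v_{k-1}$ are orthonormal, $v_k$ is orthogonal to them, and $|v_k|\le1$. It is a compact manifold with boundary $V$, and $G'\cong O(k-1)$ acts on it freely. It is obtained from the equations of $V$ by turning the $G'$-invariant equation $|v_k|^2=1$ into an inequality, and the other equations are regular on all of $\overline V$. So the framing extends over $\overline V$, and the restriction of $x$ to $G'$ is zero.

Restriction to $G'$ followed by transfer is multiplication by an equivariant self-map of $S^0$ of underlying degree $\chi(G/G')=\chi(\R P^{k-1})=1$. Such a map induces an equivalence on $\Sigma^\infty EG_+$. Therefore $x=0$.

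It follows that $[M]$ maps to zero in $\pi_*Z(B,L)$ for $B=\widetilde G_{n',k}$ with $n'$ large. By naturality, $\theta_c[M]$ maps to zero in $\pi_*Y_c(B,L)$ for every $c$. The space $B$ is obtained from $M$ by attaching cells of dimension greater than $n-k$. Hence the cofiber of $Y_c(M,\nu)\to Y_c(B,L)$ is $(c+n-k+1)$-connective. For $c=(k-1)(n-k)+1$ this number is $\dim M+2$, so the map is injective on homotopy in degree $\dim M$, and $\theta_c[M]=0$. Since $2c\ge\dim M+3$, Proposition \ref{haefliger} finishes the proof.
\end{proof}

The lower bound uses the integrality method of Atiyah and Hirzebruch \cite{AH} and of Mayer \cite{Mayer}, which was applied to homogeneous spaces in \cite{Walgenbach}. We give a direct argument that covers both parities of $k$.

\begin{proposition}\label{lower}
If $\widetilde G_{n,k}$ immerses in Euclidean space with codimension $2g$, then $g\ge l\,n-O(\log n)$.
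\end{proposition}
\begin{proof}
We may assume that $n$ is large. Let $N=n-(k-2l)$, and let $F\subset(\mathbb CP^{N-1})^l$ be defined by the equations $z_i\cdot z_j=0$ for $i\le j$ and $\overline z_i\cdot z_j=0$ for $i<j$, where the dot is the standard bilinear form. The vectors $z_i$ and $\overline z_i$ are linearly independent at each point of $F$, so the equations are regular. Let $\lambda_1,\ldots,\lambda_l$ be the tautological line bundles. The normal bundle of $F$ is a sum of nonconstant Laurent monomials in the $\lambda_i$, and this sum depends only on $l$.

The real and imaginary parts of the $z_i$, together with the last basis vector of $\R^n$ if $k$ is odd, span an oriented $k$-plane. This defines a map $F\to M$, under which the canonical bundle $\gamma$ pulls back stably to $\lambda_1+\dots+\lambda_l$. The tangent bundle of $M$ is stably $n\gamma-\gamma\otimes\gamma$. So the normal bundle of the immersion pulls back to a real bundle $\xi$ of rank $2g$, which is stably the underlying real bundle of
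\[\beta-n(\lambda_1+\dots+\lambda_l).\]
Here $\beta$ is a sum of Laurent monomials in the $\lambda_i$ that depends only on $k$. In particular, $\xi$ has a $\mathrm{Spin}^c$ structure. Let $\rho$ be the exponential class in rational $K$-theory with $\rho(\lambda)=(1+\lambda)/2$ on line bundles. A comparison of Chern characters shows that the spinor bundle of $\xi$ is rationally equal to
\[2^g\rho(\beta)\prod_{i=1}^l\rho(\lambda_i)^{-n}.\]

We push this bundle forward to $K\big((\mathbb CP^{N-1})^l\big)=\Z[u_1,\ldots,u_l]/(u_1^N,\ldots,u_l^N)$, where $u_i=\lambda_i-1$. This multiplies the expression above by the $K$-theoretic Euler class of the normal bundle of $F$. After clearing the denominator of $\rho(\beta)$ and the negative powers of the $\lambda_i$, we get a nonzero integer polynomial $R=\sum_bR_bu^b$, depending only on $k$, such that
\[2^gR(u)\prod_{i=1}^l(1+u_i/2)^{-n}\]
has integer coefficients modulo $(u_1^N,\ldots,u_l^N)$. The coefficient of $u_1^{p_1}\cdots u_l^{p_l}$ is
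\begin{equation}\label{coefficient}
2^{g-p_1-\dots-p_l}\prod_{i=1}^l\binom{-n}{p_i}\cdot\sum_bR_b\prod_{i=1}^l\phi_{b_i}(p_i),\qquad\phi_j(p)=\prod_{h=1}^j\frac{-2(p-h+1)}{n+p-h}.
\end{equation}

Let $D$ be the degree of $R$. The rational functions $\phi_0,\ldots,\phi_D$ are linearly independent, since for $j\ge1$ the function $\phi_j$ has a pole at $j-n$ and the earlier ones do not. We put the sum in (\ref{coefficient}) over the common denominator $\prod_i\prod_{h=1}^D(n+p_i-h)$. Its numerator is then a nonzero polynomial of degree at most $D$ in each $p_i$. So it is nonzero at some integer point with $N-1-D\le p_i\le N-1$ for all $i$. Its value there is an integer of size $n^{O(1)}$, and hence has $2$-adic valuation $O(\log n)$. By Kummer's theorem the binomial coefficients also have valuation $O(\log n)$. Since (\ref{coefficient}) is an integer, $g\ge p_1+\dots+p_l-O(\log n)=l\,n-O(\log n)$.
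\end{proof}

Theorem \ref{grass} follows from Propositions \ref{upper} and \ref{lower}. For even $k$, Corollary \ref{density} applies to the dimension $k(n-k)$ for almost all $n$, and it shows that the logarithmic term in Theorem \ref{grass} cannot be omitted. Table \ref{table} lists the resulting bounds. Those marked with an asterisk hold for all $n$ outside a set of density zero.

\begin{table}[h!]
\footnotesize
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{||l l l||}
\hline
 & lower bound & upper bound\\
\hline\hline
$e(n)$ & $2n-\alpha(n)+1$ & $2n-\frac23\alpha(n)+O(\log\log n)$\ $^*$\\
\hline
$\emb(\widetilde G_{n,k})$, $k$ even & $2k(n-k)-O(\log n)$ & $2k(n-k)-(\frac13-o(1))\log_2n$\ $^*$\\
\hline
$\emb(\widetilde G_{n,k})$, $k$ odd & $(2k-1)(n-k)-O(\log n)$ & $(2k-1)(n-k)+1$\\
\hline
$\emb(\widetilde G_{n,3})$ & $5n-O(\log n)$ & $5n-14$\\
\hline
\end{tabular}
\caption{}
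\label{table}
\end{table}

\begin{remark}
Let $W_n\subset H^*(\widetilde G_{n,3})$ be the subalgebra generated by the Stiefel--Whitney classes of $\gamma$, and let $\zcl$ denote zero-divisor cup-length. It is conjectured in \cite[Conjecture 4.3]{CPR} that $\zcl(\widetilde G_{n,3})=1+\zcl(W_n)$ for all $n\ge6$. This can be confirmed as follows. By \cite[Section 4]{CPR}, only the inequality $\le$ for $2^{t-1}<n\le2^t-4$ remains to be shown. In that range $H^*(\widetilde G_{n,3})$ is generated as a $W_n$-module by $1$ and two classes $x,y$ with $x^2=xy=y^2=0$ \cite[Theorem 1.1]{MW}. So if the inequality failed, there would be a nonzero product
\[\omega=(x\otimes y+y\otimes x)\zeta,\]
where $\zeta$ is a product of $\zcl(W_n)$ factors of the form $u\otimes1+1\otimes u$ with $u\in W_n$. By maximality, $(u\otimes v)\zeta=(v\otimes u)\zeta$ for all $u,v\in W_n$, so this class is invariant under the interchange of factors. Hence $(u\otimes v)\omega$ vanishes on the fundamental class of $\widetilde G_{n,3}\times\widetilde G_{n,3}$. Also, $\omega$ is annihilated by $x$ and $y$ in either factor. Poincar\'e duality gives $\omega=0$, a contradiction.
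\end{remark}

\end{document}
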